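\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Strong Feller property and ergodicity for stochastic Navier-Stokes equations in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

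We construct the Markov semigroups of the two and three dimensional Navier-Stokes (N-S) equations with additive noise of any subcritical roughness, and show that they are strong Feller when the noise is non-degenerate. In two dimensions we prove global well-posedness and exponential mixing in this whole range, with no smallness assumption. In three dimensions we extend the local solutions to a conservative, strong Feller, exponentially mixing semigroup; this includes space-time white noise. The main tool is an energy estimate carried out along the flows of the mollified velocity.

\medskip
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 60H17, 35Q30, 37A25}

\noindent{\footnotesize{\bf Keywords}: stochastic Navier-Stokes equation, strong Feller property, subcritical noise, global well-posedness, exponential mixing}

\section{Introduction}

We study the randomly forced Navier-Stokes equations on $\T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d=2,3$:
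\begin{equation}\label{ns}
\partial_tu+u\cdot\nabla u=\Delta u-\nabla p+\dot W,\qquad \dv u=0,\qquad u(0)=u_0 .
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and $W=\phi(D)\Pi W_0$. The process $W_0$ is a cylindrical Wiener process on $L^2(\T^d;\mathbb R^d)$, and $\Pi$ is the Leray projection onto divergence free fields of mean zero. Throughout, the Fourier multiplier $\phi$ satisfies
\begin{equation}\label{noise}
0\le\phi(k)=\phi(-k)\le C|k|^\theta,\qquad 0\le\theta<2-\tfrac d2 .
\end{equation}
The constant $C$ is arbitrary, so taking viscosity one is no restriction. We call the noise \emph{non-degenerate} if $\inf_{k\ne0}\phi(k)>0$. Space-time white noise is the case $\phi\equiv1$. The linear equation has solutions of every regularity below $-\alpha$, where
$$\alpha:=\theta+\tfrac d2-1\in[0,1).$$
The nonlinearity is scale invariant at $\alpha=1$, so \eqref{noise} is the entire subcritical regime.

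For trace-class noise, ergodicity in two dimensions goes back to \cite{FM95}, and to \cite{HM06} for degenerate noise. In three dimensions, strong Feller semigroups of weak solutions and their mixing were obtained in \cite{DD03,FR08,Od07}.

For space-time white noise, Da Prato and Debussche \cite{DD02} solved the two dimensional equation globally for almost every initial value with respect to its Gaussian invariant measure. Zhu and Zhu \cite{ZZ15} constructed local solutions in three dimensions. In \cite{ZZ17}, which is our starting point, they used the framework of Hairer and Mattingly \cite{HM18} to prove the strong Feller property in both dimensions, with exploding solutions sent to a cemetery state. Together with the Gaussian invariant measure, this gave non-explosion for every initial value when $d=2$.

Later work dispensed with the explicit invariant measure when $d=2$ and $\theta=0$. Hairer and Rosati \cite{HR24} proved global well-posedness for white noise plus a more regular perturbation. They point out that their argument cannot exclude explosion for any rougher noise. Hairer and Zhao \cite{HZ25} obtained uniform bounds, an invariant measure and exponential mixing when $\limsup_{k\to\infty}\phi(k)$ is small, and left open whether an invariant measure exists when it is large. Convex integration yields global but non-unique solutions for white noise in three dimensions \cite{HZZ23} and for some $\theta>0$ in two dimensions \cite{LZ25}.

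This paper treats the whole range \eqref{noise}. For every $\eta\in(\alpha,1)$ and all initial values in $\mathcal C^{-\eta}$ we prove the following.
\begin{itemize}
\item For $d=2,3$ the equation is locally well-posed (Theorem \ref{local}). For non-degenerate noise the transition probabilities are locally H\"older continuous in total variation, of every order below one (Theorem \ref{sf}). In particular the semigroup is strong Feller.
\item For $d=2$ and every $\theta<1$, solutions are global, satisfy moment bounds uniformly in time, and have an invariant measure. For non-degenerate noise it is unique and exponentially mixing (Theorem \ref{two}). This settles both questions above.
\item For $d=3$, every $\theta<\frac12$ and non-degenerate noise, the Leray regularisations converge along a subsequence to a strong Feller semigroup without cemetery. It extends the local solutions and has a unique, exponentially mixing invariant measure (Theorem \ref{three}). To our knowledge this is new even for white noise.
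\end{itemize}
For $d=3$ we prove neither non-explosion of the local solution nor uniqueness of the extension. For $d=2$ our null set may depend on $u_0$, unlike that of \cite{HR24}, and we obtain all moments rather than the stretched exponential tails of \cite{HZ25}.

The local theory follows the renormalisation group of Kupiainen \cite{Ku16} and its development by Duch \cite{Du21}. The stochastic bounds use the Gaussian Poincar\'e inequality inductively, an idea from \cite{LOTT24}. The strong Feller property comes from a shift of the noise, as in \cite{HM18}. The main new step is the energy estimate. We count only the energy by which each Littlewood-Paley block exceeds a threshold, which gives a relative of the Lyapunov function in \cite{HZ25}. The stress created by the part below the thresholds is estimated in frames moving with the mollified velocity, a device of Vasseur \cite{Va10} for the deterministic equation. These frames are adapted, so the noise has the same law in each of them. They also preserve volume, so the errors add up to a small multiple of the dissipation.

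Section 2 constructs local solutions, and Section 3 proves the strong Feller property. Section 4 contains the energy estimate, which is applied to $d=2$ in Section 5 and to $d=3$ in Section 6. The Appendix states the form of Harris' theorem that we use.

\section{N-S equation by multiscale expansion}

\subsection{Preliminaries}

Fix $\alpha<\beta<\eta<1$. The letters $L,M,N,n$ denote elements of $\{1,2,4,\dots\}$, and $\ell$ is such an element or $\infty$. Let $\chi:\mathbb R\to[0,1]$ be even, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$, with $\sqrt\chi$ and $\sqrt{1-\chi}$ smooth. Put
$$S_N=\chi(|D|/N),\qquad S_\infty=1,\qquad\Delta_N=S_N-S_{N/2},\qquad\Lambda_N=\Delta_N^{1/2}.$$
A function has \emph{frequency $\le N$} if its spatial spectrum lies in $\{|k|\le N\}$. The state space $U=\mathcal C^{-\eta}$ is the closure of the smooth divergence free fields of mean zero under $\|u\|_{-\eta}=\sup_NN^{-\eta}\|\Delta_Nu\|_\infty$.

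We normalise Lebesgue measure on $\T^d$, work on a fixed interval $[0,T]$ with $T\geq1$, and extend functions by zero to negative times. Implicit constants may depend on $T$, the exponents and the bounds on $\phi$. They never depend on $n$, $\ell$ or other dyadic indices. The letter $b$ is an arbitrarily large exponent.

Write $R=S_\ell$ and $f\star g=Rf\otimes g$, where $(\dv F)_j=\sum_i\partial_iF_{ij}$. We approximate \eqref{ns} by
\begin{equation}\label{app}
\partial_tu=\Delta u-\Pi\dv(u\star u)+S_n\dot W,\qquad u(0)=u_0\in U .
\end{equation}
The N-S equation corresponds to $\ell=\infty$. Finite $\ell$ is Leray's regularisation and is needed only in Section 6. By classical theory, \eqref{app} has a unique maximal mild solution $u^{n,\ell}$, which is global if $d=2$ or $\ell<\infty$. The mild form is $u=e^{t\Delta}u_0+z+G(u\star u)$, where
$$Gf(t)=-\int_0^te^{(t-s)\Delta}\Pi\dv f(s)\,ds,\qquad z=G\Xi,\qquad\Xi=-\nabla\Delta^{-1}S_n\dot W.$$
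Set $G_N=\Delta_NG$ and $G_{>N}=(1-S_N)G$. These operators annihilate functions that are constant in space. The kernel of $G_N$ satisfies
\begin{equation}\label{ker}
|\Gamma_N(r,x)|\lesssim_b N^{d+1}e^{-N^2r/8}(1+N|x|)^{-b},\qquad r\ge0.
\end{equation}

\begin{definition}
Let $\omega_N(x)=(1+(N\wedge\ell)|x|)^6$ and $J_Nf(t)=N^2\int_0^te^{-N^2(t-s)}f(s)\,ds$. For $m\ge1$, an $m$-linear map $A$ is \emph{dominated} by a positive measure $\mu$ on $([0,\infty)\times\T^d)^m$ if
$$|A(f_1,\dots,f_m)(t,x)|\le\int\prod_i|f_i(t-r_i,x-x_i)|\,d\mu .$$
The \emph{$N$-mass} of $\mu$ is $\int\max_i\omega_N(x_i)\,d\mu$. We let $\|A\|_N$ be the infimum of the $N$-masses of measures that dominate $S_{2N}A$ on bounded inputs of frequency $\le2N$. For $m=0$, that is, for a field $A$, we put $\|A\|_N=\|J_NS_{2N}A\|_{L^\infty_{t,x}}$.
\end{definition}

These seminorms have two elementary properties.
\begin{itemize}
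\item[(N1)] $\|A\|_M\le C_0\|A\|_N$ for $M\le N$, with $C_0$ independent of $m$.
\item[(N2)] Substituting a function $f$ of frequency $\le2N$ into an input of $A$ multiplies $\|A\|_N$ by at most $\|f\|_\infty$. Substituting $G_NA'$ multiplies it by at most $CN^{-1}\|A'\|_N$. If no input remains, the resulting bound also holds without $J_N$.
\end{itemize}
Both follow from \eqref{ker} and $\omega_N(x+x')\le\omega_N(x)\omega_N(x')$. For fields one also uses that $J_M(1+N^{-2}\partial_t)$ is bounded on $L^\infty$ and that $G_N\partial_t=\Delta G_N-\Delta_N\Pi\dv$.

\subsection{The solution at small scales}

A \emph{tree} is a finite planar binary tree with at least one internal vertex. Each leaf is either an input or a noise leaf. Each noise leaf, and each edge between internal vertices, has a dyadic label. We read a noise leaf with label $N$ as $\Delta_Nz$, an edge with label $N$ as $G_N$, and an internal vertex as $\star$. A tree $\tau$ with $m$ inputs is thus a random $m$-linear map. Put $\hat\tau=\tau-\E\tau$ if $m=0$ and $\hat\tau=\tau$ otherwise. By translation invariance, $\E\tau$ is constant in space when $m=0$.

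\begin{lemma}\label{tree}
Let $\tau$ have $m$ inputs, noise labels $N_1,\dots,N_j$, and all its labels in $(M,\bar N]$. For all $p<\infty$ and $\varepsilon>0$,
$$\big\|\,\|\hat\tau\|_M\big\|_{L^p(\Omega)}\lesssim_{p,\varepsilon,j,m}\bar N^\varepsilon M^{2-m}\prod_iN_i^{\alpha-1}.$$
\end{lemma}

\begin{proof}
Write $X\lessapprox B$ if $\|X\|_{L^p(\Omega)}\lesssim\bar N^\varepsilon B$ for all $p,\varepsilon$. All random fields below lie in a fixed finite sum of Wiener chaoses and are $\frac12$-H\"older in $L^2(\Omega)$ with constant $O(\bar N^C)$. Hence a pointwise $L^2(\Omega)$ bound $B\ge\bar N^{-C}$ implies that the supremum is $\lessapprox B$. This follows from hypercontractivity, Kolmogorov's criterion and a union bound over a grid of polynomially small mesh. In particular $\|\Delta_Nz\|_\infty\lessapprox N^\alpha$ for $N\le\bar N$.

We prove the lemma with two generalisations. First, let $\bar z$ be defined like $z$ but with $\phi(k)=|k|^\theta$. Any noise leaf may carry, in place of $z$, one of a sequence of independent copies of $\bar z$, independent of $W$. Second, write $G_N=\int G_N^r\,\pi_N(dr)$, where $\pi_N$ is the exponential law of rate $N^2/8$ and
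$$G_N^rf(t)=8N^{-2}e^{N^2r/8}\,\Gamma_N(r)*f(t-r).$$
Any edge on a path from the root to an input may be \emph{frozen}, meaning that it carries $G_N^r$. The bounds will be uniform in the lags $r$. We use induction on the number of labels. The only tree without labels is $f_1\star f_2$, for which the claim is clear.

\emph{Step 1: cutting at the smallest label.} Let $N\ge2M$ be the smallest label. Cut the $e$ edges and the $j'$ noise leaves with label $N$. This leaves $e+1$ trees with fewer labels, all greater than $N$, and with $m+e+j'$ inputs in total. A piece without inputs hangs from an unfrozen $G_N$, so we may centre it. The induction hypothesis at scale $N$, (N2) and H\"older's inequality give
\begin{equation}\label{cut}
\|\tau\|_N\lessapprox N^{2(e+1)-(m+e+j')}N^{-e}N^{j'\alpha}\prod_{N_i>N}N_i^{\alpha-1}=N^{2-m}\prod_iN_i^{\alpha-1}=:B .
\end{equation}
For $m=0$ this also bounds $\|S_{2N}\tau\|_\infty$. For $m\ge2$ the claim follows from (N1). For $m\le1$ we must gain a factor $(M/N)^{2-m}$.

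If $N\ge4\ell$, then $R$ annihilates every labelled line. The only nonzero tree with $m\le1$ is then $f\star\Delta_Nz$, and its seminorm at scale $M$ vanishes unless $N\lesssim M$. We may therefore assume $N<4\ell$.

\emph{Step 2: decorrelation.} If $m=0$, let $A=S_{2N}\tau$. If $m=1$, Minkowski's inequality allows us to freeze all edges between the root and the input; let $r$ be their total lag. In this case let $A=S_{2N}\tau(f)$, where $f$ is deterministic, independent of time, of frequency $\le4M$, and $\|f\|_\infty\le1$.

Let $A_i$ be obtained from $A$ by putting a fresh copy of $\bar z$ in the $i$th noise leaf. Since $\phi(k)\lesssim|k|^\theta$, the Gaussian Poincar\'e inequality and the Leibniz rule give
\begin{equation}\label{poinc}
\operatorname{Var}\lambda(A)\lesssim\sum_i\E|\lambda(A_i)|^2
\end{equation}
for every deterministic linear functional $\lambda$. We claim that
\begin{equation}\label{cov}
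|\E A_i(t,x)\otimes A_i(t',x')|\lesssim\bar N^\varepsilon B^2(1+N|x-x'|+N^2|t-t'|)^{-b},
\end{equation}
where $t=t'$ if $m=1$. Without the decaying factor, this is Step 1. With $\bar N^C$ in place of $\bar N^\varepsilon B^2$, and $C$ independent of $b$, it follows by taking absolute values of all kernels. Indeed, $A_i$ is linear in the fresh field $\Delta_{N_i}\bar z$, and both the covariance of this field and all kernels in $A_i$ decay rapidly at scale $1/N$. A geometric mean of the two bounds, with small weight on the second, gives \eqref{cov}.

If $m=0$, the kernel of $J_MS_{2M}$ has squared $L^2$ norm $O(M^{d+2})$. By \eqref{poinc} and \eqref{cov}, the variance of $J_MS_{2M}A(t,x)$ is $\lesssim\bar N^\varepsilon B^2(M/N)^{d+2}$. Since $d\ge2$, the claim follows.

\emph{Step 3: one input.} In the same way, the variance of $S_{2M}A(t,x)$ is $\lesssim\bar N^\varepsilon B^2(M/N)^d$. To bound the mean, let $\iota f(x)=-f(-x)$ for vector fields and $\iota F(x)=F(-x)$ for matrix fields. The map $\iota$ commutes with $\star$, $G_N$ and $G^r_N$, and preserves the law of the noises. For a constant vector $c$, the field $\E\tau(c)$ is constant in space, so
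$$\E\tau(c)=\iota\E\tau(c)=\E\tau(-c)=0.$$
We may thus replace $f$ by $f-f(x)$ when computing $\E A(t,x)$. Then \eqref{cut} gives
$$|\E A(t,x)|\lesssim\bar N^\varepsilon B\sup_{x'}\frac{|f(x-x')-f(x)|}{\omega_N(x')}\lesssim\bar N^\varepsilon B\frac MN .$$
Now take for $f$ the translates of the kernel of $S_{2M}$, normalised by $M^{-d}$ and multiplied by a basis vector. The spatial kernel $k(t,x,x')$ of $S_{2M}\tau S_{2M}$, which acts on the input at time $t-r$, then satisfies $\sup|k|\lessapprox M^dB\,M/N$. Taking absolute values gives $\sup(1+M|x-x'|)^b|k|\lessapprox\bar N^C$. Interpolating as before yields $\|\tau\|_M\lessapprox B\,M/N$.
\end{proof}

We now sum over trees of all orders.

\begin{proposition}\label{small}
There are a dyadic random variable $N_*=N_*(W)$ with $\PP(N_*>M)\lesssim_bM^{-b}$, and deterministic matrices $c_M(t)$ depending on $n,\ell$, with the following properties. For $M\ge N_*$ and all $n,\ell$, the equation
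$$Z=(1-S_M)\big(z+G(Z\star Z)\big)$$
has a unique bounded solution on $[0,T]$. Put
$$Z'=S_M\big(z+G(Z\star Z)\big),\qquad Vf=Z\star f+f\star Z,\qquad V_N=V(1-G_{>N}V)^{-1}.$$
\begin{itemize}
\item[(i)] $\|\Delta_NZ\|_\infty\lesssim N^\beta$, $\ \|Z\star Z-c_M\|_M+\|\Xi\|_M\lesssim M^{1+\beta}$, and $\|Z'\|_\infty\lesssim M^2$.
\item[(ii)] For $N'\ge N\ge M$, the operator $S_{2N}V_N$ is dominated, on inputs of frequency $\le2N'$, by a measure of $N$-mass $\lesssim(N')^\beta$.
\item[(iii)] Almost surely, if $n\to\infty$ and $\ell$ tends to a finite or infinite limit, then $Z$ converges in $C([0,T];U)$ and $Z'$ converges uniformly. Each operator in (ii) converges, in the sense that its difference from the limit is dominated by measures whose mass tends to zero.
\end{itemize}
\end{proposition}

For fixed $n$, the inverse in the definition of $V_N$ exists as a Volterra series.

\begin{proof}
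\emph{Step 1: definition of $N_*$.} Let $F_N^{j,m}$ be the sum of all trees with $j$ noise leaves, $m$ inputs and labels greater than $N$. Let $\hat F_N^{j,m}$ be the corresponding sum of the $\hat\tau$. Always $j+m\ge2$. By \eqref{ker}, $F_N^{0,m}$ is dominated on all bounded inputs by a measure of $N$-mass at most $C^mN^{2-m}$.

For $j\ge1$, a tree contributes on inputs of frequency $\le2N$ only if its largest label $\bar N$ is $\lesssim\max_iN_i$. It does not change when $n$ or $\ell$ is increased beyond $2\bar N$. So summing over edge labels and taking the supremum over $n,\ell$ costs only a power of $\log\bar N$. Lemma \ref{tree} gives
\begin{equation}\label{coef}
\Big\|\sup_{n,\ell}\|\hat F_N^{j,m}\|_N\Big\|_{L^p(\Omega)}\lesssim N^{2-m-j(1-\alpha)+\varepsilon}.
\end{equation}
By dominated convergence, each $\hat F_N^{j,m}$ converges almost surely in the limit considered in (iii).

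Let $\delta=(\beta-\alpha)/3$. Choose $j_0\ge2$ with $8C_02^{-\delta j_0}\le1$, and let $C_1=1+\sup_{N,\ell}\|F_N^{0,2}\|_N$. Let $N_*$ be the least dyadic number, above a large constant $N_0$, such that for all $N\ge N_*$ and all $n,\ell$,
\begin{equation}\label{good}
\sum_{j+m\le j_0}N^{j\delta+m\beta}\|\hat F_N^{j,m}\|_N\le C_1N^{2\beta},\qquad\|\Delta_Nz\|_\infty\le N^{\beta-2\delta},\qquad\|\Xi\|_N\le N^{1+\beta}.
\end{equation}
By \eqref{coef}, the term of index $(j,m)$ has moments of size $N^{2\beta-(j+m-2)(1-\beta)-2j\delta+\varepsilon}$. The two Gaussian quantities have moments of size $N^{\alpha+\varepsilon}$ and $N^{1+\alpha+\varepsilon}$. Markov's inequality gives the tail bound for $N_*$.

\emph{Step 2: all orders.} Put $c_N=\sum_{j\le j_0}\E F_N^{j,0}$, and consider the formal series $F_N=\sum_{j,m} F_N^{j,m}$. Cutting a tree at the lines of label $N$ nearest to its root gives
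\begin{equation}\label{rg}
F_{N/2}(f)=F_N\big(f+\Delta_Nz+G_NF_{N/2}(f)\big).
\end{equation}
This identity persists if $c_N$ is subtracted from $F_N$ and from $F_{N/2}$. We claim that for $N\ge N_*$,
\begin{equation}\label{major}
\sum_{j,m}N^{j\delta+m\beta}\|(F_N-c_N)^{j,m}\|_N\le2C_1N^{2\beta}.
\end{equation}
For $N\ge2n$ only $j=0$ occurs, and the claim follows from the bound $C^mN^{2-m}$. Suppose that it holds at $N\ge2N_*$. Give a noise leaf the weight $N^\delta$ and an input the weight $2^\delta(N/2)^\beta$. For $N_0$ large,
\begin{equation}\label{arg}
2^{\delta-\beta}N^\beta+N^\delta\|\Delta_Nz\|_\infty+CN^{-1}\cdot2C_1N^{2\beta}\le2^{-\beta/2}N^\beta .
\end{equation}
In \eqref{rg}, a term of total degree $j+m$ on the left involves only terms of $F_{N/2}$ of smaller degree on the right. Induction on the degree, using (N2) and \eqref{arg}, gives
\begin{equation}\label{inter}
\sum_{j,m}2^{\delta(j+m)}(N/2)^{j\delta+m\beta}\|(F_{N/2}-c_N)^{j,m}\|_N\le2C_1N^{2\beta}.
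\end{equation}
By (N1), the terms with $j+m>j_0$ in \eqref{major} at scale $N/2$ sum to at most $2C_0C_12^{-\delta j_0}N^{2\beta}\le C_1(N/2)^{2\beta}$. The other terms are bounded by \eqref{good}. This proves \eqref{major}.

\emph{Step 3: identification.} Let $N\ge N_*$, and let $f_N=f$ have frequency $\le2N$ and $\|f\|_\infty\le N^\beta$. For $L>N$ define
$$f_L=f_{L/2}+\Delta_Lz+G_LF_{L/2}(f_{L/2}).$$
By \eqref{arg} and \eqref{inter}, $\|f_L\|_\infty\le2^{-\beta/2}L^\beta$. By \eqref{rg},
$$S_{2N}F_N(f)=S_{2N}F_L(f_L),\qquad f_L=f+(S_L-S_N)\big(z+GF_L(f_L)\big).$$
For $L\ge2n$ we have $\|F_L(f_L)-f_L\star f_L\|_\infty\lesssim L^{-1}\|f_L\|_\infty^3$, and hence $\|f_{2L}-f_L\|_\infty\lesssim L^{\beta-1}\|f_L\|_\infty$. So $f_L$ converges uniformly to a function $Y$ with
$$Y=f+(1-S_N)\big(z+G(Y\star Y)\big),\qquad S_{2N}F_N(f)=S_{2N}(Y\star Y).$$
Bounded solutions of this Volterra equation are unique and depend smoothly on $f$.

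Starting from $f_M=0$ we obtain $Z$, and the first two bounds in (i). The third follows from $Z'=S_MG(\Xi+Z\star Z-c_M)$. Differentiating in $f$ at the corresponding $f_N$ gives $S_{2N}V_N=S_{2N}DF_N(f_N)$ on inputs of frequency $\le2N$. Since $\|f_N\|_\infty\le2^{-\beta/2}N^\beta$, \eqref{major} yields $\|V_N\|_N\lesssim N^\beta$. This is (ii) for $N'=N$.

For $2M\le L\le N'$, the resolvent identity gives
\begin{equation}\label{res}
V_{L/2}=V_{N'}+\sum_{L\le L'\le N'}V_{L'}G_{L'}V_{L'/2}.
\end{equation}
Let $x_L$ be the infimum of the $L$-masses of measures dominating $S_{2L}V_{L/2}$ on inputs of frequency $\le2N'$. It is finite for fixed $n$, and
$$x_L\le C(N')^\beta+C\sum_{L\le L'\le N'}(L')^{\beta-1}x_{L'}.$$
For $N_0$ large the sum can be absorbed, which proves (ii).

Finally, the series for $F_N$ and $DF_N$ above converge geometrically, uniformly in $n,\ell$. Their coefficients converge, modulo spatial constants when $m=0$; for the seminorms in \eqref{inter} this follows from \eqref{rg}. Hence $Z'$, each $f_N$ and each $S_{2N}DF_N(f_N)$ converge. Together with (i) and the contractive system \eqref{res}, this gives (iii).
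\end{proof}

\subsection{N-S equation on $\T^d$}

For nonnegative functions of time, write $f\preceq g$ if $f\lesssim\mu*g$ for some probability measure $\mu$ on $[0,\infty)$. This relation is transitive and is preserved by squaring and by finite sums. It implies the corresponding bound in every $L^a(0,t)$, $a\geq1$. If $f_i\preceq c_ig$ uniformly in $i$, then $\sum f_i\preceq(\sum c_i)g$. If $f$ is bounded and $f\preceq g+\varepsilon f$ with $\varepsilon$ small enough, iteration gives $f\preceq g$.

Let $\nu_M$ be the probability measure on $\T^d$ with density proportional to $(1+M|x|)^{-6}$. In the next lemma $\|\cdot\|_p$ is the norm of $L^p(\nu)$, where $\nu$ is either Lebesgue measure or, if $M\le\ell$, the measure $\nu_M$. In both cases translation by $x$ has norm at most $\omega_M(x)$.

\begin{lemma}\label{lin}
Let $M\ge N_*$ and $p\in[2,\infty]$. Suppose that $u=h+z+G(u\star u)$. Put $v=u-Z$ and $H(t)=\sup_{N>M}N^\eta\|\Delta_Nh(t)\|_{p/2}$. For $N\ge2M$ we have $S_{2N}Vv=f_1+f_2$, where
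\begin{equation}\label{Vv}
\|f_1\|_p\preceq N^\beta\|v\|_p,\qquad\|f_2\|_{p/2}\preceq N^{\beta-1}\|v\|_p^2+H .
\end{equation}
For $N\ge4M$ and $A\ge N^\beta$,
\begin{equation}\label{trunc}
\big\|\,|\Delta_N(v-h)|\wedge A\,\big\|_p^2\preceq AN^{-1}\big(\|v\|_p^2+H\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $v=h+Z'+G(Vv+v\star v)$ and $(1-S_N)Z'=0$. Therefore
\begin{equation}\label{ident}
Vv=V_NS_Nv+\sum_{N'>N}V_N\Delta_{N'}\big(h+G(v\star v)\big).
\end{equation}
Proposition \ref{small}(ii), \eqref{ker} and $\beta<\eta$ give \eqref{Vv}. For $N\ge4M$ we have $\Delta_N(v-h)=G_Nf_1+G_N(f_2+v\star v)$. Now use $|s+s'|\wedge A\le|s|+(A|s'|)^{1/2}$.
\end{proof}

Set
$$q=\frac8{1+3\eta}\in\Big(2,\frac2\eta\Big),\qquad E_t=L^q\big([0,t];C(\T^d)\big),\qquad\eta_1=\max\Big(\beta,\frac{3\eta-1}2\Big)<\eta .$$

\begin{theorem}\label{local}
Almost surely, for every $\ell$ and $u_0\in U$ there are $\zeta\in(0,\infty]$ and $u=u^\ell\in C([0,\zeta);U)$ with the following properties. If $n_i\to\infty$, $\ell_i\to\ell$ and $u_0^i\to u_0$ in $U$, then the corresponding solutions of \eqref{app} converge to $u$ in $U$, locally uniformly on $[0,\zeta)$. If $\zeta<\infty$, then $\limsup_{t\uparrow\zeta}\|u(t)\|_{-\eta}=\infty$.

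If $1+\|u_0\|_{-\eta}\le A$ and $M\ge N_*$, then $\zeta>t_0(A,M):=(CAM)^{-C}$ and
\begin{equation}\label{smooth}
\sup_{t\le t_0}\|u(t)-e^{t\Delta}u_0\|_{-\eta_1}\le C(A,M).
\end{equation}
\end{theorem}

\begin{proof}
Let $h=e^{t\Delta}u_0$ and $p=\infty$. Then $\|h(t)\|_\infty\lesssim At^{-\eta/2}$ and $H(t)\lesssim At^{-\eta}$, so $\|h\|_{E_T}+\|H\|_{L^{q/2}}\lesssim A$. With $\hat N=N\vee2M$, define
$$\cA=\sum_NG_NV_{\hat N}S_{\hat N},\qquad\cA'=\sum_NG_NV_{\hat N}(1-S_{\hat N}),\qquad\cB=G+\cA'G .$$
By \eqref{ident}, the function $v=u^{n,\ell}-Z$ solves
\begin{equation}\label{fix}
v=Z'+(1+\cA')h+\cA v+\cB(v\star v).
\end{equation}
On an interval of length $t$, the norm of $G_N$ is $\lesssim N(t\wedge N^{-2})$ on $L^qL^\infty$. From $L^{q/2}L^\infty$ to $L^qL^\infty$ it is $\lesssim N(t\wedge N^{-2})^{1-1/q}$. Proposition \ref{small}(ii) therefore gives $\|\cA'h\|_{E_T}\lesssim A$ and, on any such interval,
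\begin{equation}\label{ops}
\|\cA\|_{L^qL^\infty\to L^qL^\infty}\lesssim Mt^{(1-\beta)/2},\qquad\|\cB\|_{L^{q/2}L^\infty\to L^qL^\infty}\lesssim t^{1/2-1/q}.
\end{equation}
These operators are causal. By Proposition \ref{small}(iii) and dominated convergence, $\cA$, $\cB$ and $\cA'h$ converge in norm, while $R$ converges strongly on $E_T$. We apply the contraction principle on successive short intervals. It shows that the limit of \eqref{fix} has a unique maximal solution $v$, whose $E_t$ norm diverges if it ceases to exist. The approximate solutions converge to it in $E_t$ before that time. Moreover, $v$ and its approximations exist on $[0,t_0]$, with norm $\lesssim AM^2$.

The norm of $G_N$ from $L^aL^\infty$ to $L^\infty_{t,x}$ is $\lesssim N^{2/a-1}$. So \eqref{Vv} bounds $\|\Delta_N(v-h)\|_{L^\infty_{t,x}}$ by $N^{\eta_1}$ times a constant depending on $A$, $M$ and $\|v\|_{E_t}$. Each of these blocks is continuous and converges uniformly. Hence $u=Z+v$ satisfies \eqref{smooth}, and the convergence holds in $C([0,t];U)$.

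Suppose that $\|u\|_{-\eta}$ stays bounded on the interval of existence. Then $|\Delta_N(v-h)|\le A'N^\eta$ for some $A'\geq1$. Integrate \eqref{trunc} in time, pass to the limit, and sum over $N>L\ge4M$. This gives
$$\|v\|_{E_t}\lesssim A+A'L^\eta+(A'L^{\eta-1})^{1/2}\big(\|v\|_{E_t}+A^{1/2}\big).$$
For large $L$ this bounds $\|v\|_{E_t}$ uniformly in $t$, which proves the explosion criterion. Convergence and this criterion determine $(u,\zeta)$. So the construction does not depend on $M$ and is consistent as $T$ increases.
\end{proof}

Put $u(t)=\dagger$ for $t\ge\zeta$, where $\dagger$ is an isolated absorbing point. The event $\{\zeta>t\}$ is the event that the approximations converge in $C([0,t];U)$. Thus $u$ is adapted and jointly measurable in $u_0$ and the noise. Since the theorem allows varying initial values, the flow property of \eqref{app} passes to the limit. Hence $u$ is a Markov process on $U\cup\{\dagger\}$. We denote its semigroup by $P_t^\ell$, or simply $P_t$.

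\begin{remark}
For $\phi\equiv1$ and $\ell=\infty$ these are the solutions of \cite{DD02,ZZ15}, which also arise by mollifying the noise without adding a counterterm. Zero mean matters only for the long time statements. A spatial mean, with or without a Brownian part, can be included in $h$ here and in Section 3.
\end{remark}

\section{Strong Feller property}

We normalise total variation so that mutually singular probability measures have distance one.

\begin{theorem}\label{sf}
Let $d=2,3$ and let the noise be non-degenerate. For every $a\in(0,1)$ there is $C$, independent of $\ell$, such that for $t>0$, $A\ge1$ and $\|u_0\|_{-\eta},\|u_0'\|_{-\eta}\le A$,
\begin{equation}\label{tv}
\|P_t(u_0,\cdot)-P_t(u_0',\cdot)\|_\TV\le C(1+t^{-1})A^C\|u_0-u_0'\|_{-\eta}^a .
\end{equation}
In particular $(P_t)$ is strong Feller. If both solutions are almost surely global, then also
\begin{equation}\label{overlap}
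\|P_1(u_0,\cdot)-P_1(u_0',\cdot)\|_\TV\le1-c(A),
\end{equation}
with $c(A)>0$ independent of $\ell$.
\end{theorem}

\begin{proof}
Take $T=1$. Fix $M$ and $t\le t_0(2A,M)$, and let $\Omega_M=\{N_*\le M\}$. Let $u^n$ solve \eqref{app} from $u_0$, and let $\varrho^n$ solve, for $s\le t$,
$$\partial_s\varrho=\Delta\varrho-\Pi\dv\big(u^n\star\varrho+\varrho\star u^n+(1-s/t)\,\varrho\star\varrho\big),\qquad\varrho(0)=u_0'-u_0 .$$
Then $u^n+(1-s/t)\varrho^n$ solves \eqref{app} from $u_0'$ with the additional force $g^n=-\varrho^n/t$. At time $t$ it equals $u^n(t)$.

On $\Omega_M$, the derivation of \eqref{fix} gives
$$\varrho=(1+\cA')e^{s\Delta}(u_0'-u_0)+\cA\varrho+\cB\big(v\star\varrho+\varrho\star v+(1-s/t)\,\varrho\star\varrho\big).$$
Enlarge the constant in $t_0$ if necessary. By \eqref{ops}, $g^n$ then converges in $E_t$, and
$$\|g^n\|_{L^2_{s,x}}\le\|g^n\|_{E_t}\le D/2,\qquad D:=Ct^{-1}\|u_0-u_0'\|_{-\eta}.$$

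On the whole probability space, let $\tilde g^n$ equal $g^n$ until its $L^2_{s,x}$ norm reaches $D$ or one of the equations explodes, and zero afterwards. This process is adapted. Let $\tilde u^n$ solve \eqref{app} from $u_0'$ with $W$ replaced by $W+\int_0^\cdot\tilde g^n$. On $\Omega_M$ its additional force is $S_ng^n$, which has the same limit in $E_t$ as $g^n$. A force $g$ adds to $h$ a term whose $N$th block has $E_t$ norm $\lesssim N^{-2}\|g\|_{E_t}$. So the stability argument of Theorem \ref{local} applies, and $\tilde u^n(t)\to u(t)$ in $U$ on $\Omega_M$.

By non-degeneracy and Girsanov's theorem, there is a density $\rho_n$ under which $W+\int_0^\cdot\tilde g^n$ has the law of $W$. It satisfies $\E|\rho_n-1|\lesssim D$ and $\E\rho_n^{-1}\le e^{CD^2}$. For continuous $\Psi:U\cup\{\dagger\}\to[0,1]$ we obtain
$$P_t\Psi(u_0)\le\liminf_n\E\Psi(\tilde u^n(t))+\PP(\Omega_M^c)\le P_t\Psi(u_0')+CD+2\PP(\Omega_M^c).$$
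Total variation distance does not increase with time. Hence for all $t>0$ and all $M$, the left side of \eqref{tv} is at most
$$C\big(t^{-1}+(CAM)^C\big)\|u_0-u_0'\|_{-\eta}+C_bM^{-b}.$$
We may assume $0<\|u_0-u_0'\|_{-\eta}\le1$. Choosing $M\simeq\|u_0-u_0'\|_{-\eta}^{-(1-a)/C}$ and $b$ large proves \eqref{tv}.

For \eqref{overlap}, fix $M$ with $\PP(\Omega_M^c)\le\frac12$ and take $t=t_0(2A,M)$. Then $D\le C(A)$. The approximations from $u_0'$ now converge almost surely, so the Cauchy-Schwarz inequality gives
$$P_t\Psi(u_0)\le e^{CD^2}\big(P_t\Psi(u_0')\big)^{1/2}+\tfrac12 .$$
Thus either $P_t\Psi(u_0)\le\frac34$ or $P_t\Psi(u_0')\ge e^{-2CD^2}/16$, and \eqref{overlap} follows.
\end{proof}

\section{Energy estimate}

In this section $d=2$ or $\ell<\infty$, so that \eqref{app} has global solutions. Set
$$\kappa=\frac{1-\eta}8,\qquad\gamma=1-4\kappa=\frac{1+\eta}2,\qquad p_0=\frac{10}\kappa .$$

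\subsection{The energy above a threshold}

Define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(s)=(|s|\wedge1)^{p_0-2}$. Then $|s-\varphi'(s)|\le1$. For $j=0,1,2$ we have $|\varphi^{(j)}(s)|\simeq\psi_j(|s|)$, where $\psi_j(s)=s^{p_0-j}\wedge s^{2-j}$ is nondecreasing and doubling. By Jensen's inequality and doubling,
\begin{equation}\label{jensen}
\int\varphi(k*f)\lesssim\int\varphi(f)\qquad\text{if }\|k\|_{L^1}\lesssim1 .
\end{equation}
Let $t_L=\varepsilon_0L^\gamma$, with $\varepsilon_0$ chosen below, and let $\varphi_L(s)=t_L^2\varphi(s/t_L)$. Scalar functions act on vectors componentwise, and integrals include the sum over components. With $u_L=\Lambda_Lu$, put
$$\cE_L=\int\varphi_L(u_L),\qquad\cE(u)=\sum_L\cE_L,\qquad\cD(u)=\sum_L\int\varphi_L''(u_L)|\nabla u_L|^2 .$$
The $L$th terms are $\lesssim L^{4-4\kappa p_0}\|u\|_{-\eta}^{p_0}$. Hence $\cE$ and $\cD$ are continuous on $U$, and $\cE(u)\lesssim\|u\|_{-\eta}^{p_0}$. We split $u=w+y$, where
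$$a_L=\varphi_L'(u_L),\qquad w=\Pi\sum_L\Lambda_La_L,\qquad y=\Pi\sum_L\Lambda_L(u_L-a_L).$$
Finally, let $\cT_L=\Lambda_L\Pi\dv$ and
$$C_L(f,g)=\cT_L(f\star g)-S_LRf\cdot\nabla\Lambda_Lg,\qquad B_L=C_L(w,w)+C_L(w,y)+C_L(y,w).$$

\begin{lemma}\label{basic}
With constants independent of $\varepsilon_0$ and $T$,
\begin{gather}
\|a_L\|_2^2\lesssim\cE_L,\quad\|w\|_2^2\lesssim\cE,\quad\|\nabla w\|_2^2\lesssim\sum_LL^2\cE_L\lesssim\cD,\quad\|\Lambda_Ly\|_\infty\lesssim t_L,\label{wy}\\
\|C_L(w,w)\|_1\lesssim L^{-1}\cD,\qquad\|C_L(w,y)\|_2+\|C_L(y,w)\|_2\lesssim t_L\cD^{1/2}.\label{comm}
\end{gather}
If $\varepsilon_0$ is small, then for smooth $u$,
\begin{equation}\label{coerc}
\sum_L\langle a_L,\Delta u_L-B_L\rangle\le-\tfrac12\cD .
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{wy} only $\sum L^2\cE_L\lesssim\cD$ needs an argument; it is a nonlinear Bernstein inequality, compare \cite{Pl00}. A component $f$ of $u_L/t_L$ can be written as $L^{-1}\dv(k*f)$ with $\|k\|_{L^1}\lesssim1$. Integration by parts gives
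$$\int\varphi(f)\le\int f\varphi'(f)\le L^{-1}\Big(\int\varphi''(f)|\nabla f|^2\Big)^{1/2}\Big(\int\varphi''(f)|k*f|^2\Big)^{1/2}.$$
The last integral is $\lesssim\int\varphi(f)$, by \eqref{jensen} and $\varphi''(s)(s')^2\lesssim\varphi(s)+\varphi(s')$.

Let $k_L$ be the kernel of $\cT_L$, so that $\int|k_L(x)||x|^jdx\lesssim L^{1-j}$. As in \cite{CET94}, for divergence free $f,g$ we have
$$C_L(f,g)(x)=\int k_L(x')\big[(Rf(x-x')-S_LRf(x))\otimes(g(x-x')-g(x))\big]dx'.$$
This gives the first bound in \eqref{comm}. It also gives $\|C_L(w,g)\|_2+\|C_L(g,w)\|_2\lesssim\|\nabla w\|_2\|g\|_\infty$, which we apply to $g=S_{8L}y$. For $g=\Delta_Ny$ with $N\ge16L$, only $(1-S_{N/8})w$ contributes, and the bound improves to $LN^{-1}t_N\|\nabla w\|_2$. Summing over $N$ proves \eqref{comm}.

Incompressibility gives $\sum_L\langle\Lambda_Lw,C_L(w,w)\rangle=0$. Moreover $a_L-\Lambda_Lw=\Lambda_Ly-(u_L-a_L)=O(t_L)$. Hence $|\sum_L\langle a_L,B_L\rangle|\lesssim\varepsilon_0\sum_LL^{\gamma-1}\cD$. Since $\sum_L\langle a_L,\Delta u_L\rangle=-\cD$, we obtain \eqref{coerc}.
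\end{proof}

We now fix $\varepsilon_0$ and allow constants to depend on it. Since $\gamma\ge\frac12$ and $d\le3$, \eqref{wy} implies
\begin{equation}\label{embed}
\|u\|_{H^{-1}}\lesssim1+\cE^{1/2},\qquad\|u\|_{-\gamma}\lesssim1+\cD^{1/2}.
\end{equation}

\subsection{The stress below the threshold}

Let $u=u^{n,\ell}$ start from a smooth $u_0$ with $\cE(u_0)\le K^2$, where $K$ is large. Let $M_0$ be the largest dyadic number with $M_0^2\le K$, and put
$$\mathbf D=K^2+\int_0^T\cD(u)\,dt,\qquad\bar u_M=S_MRu .$$
Lemma \ref{basic} leaves out the noise and the stress $y\star y$. The next lemma writes their sum as a damped material derivative plus a small error.

\begin{lemma}\label{key}
Outside an event of probability $\lesssim_bK^{-b}$, the following holds for every $M\ge M_0$. There are matrix fields $Q_M$ and $\sigma_M$, with $Q_M$ weakly continuous in time, such that
\begin{equation}\label{stress}
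S_M(y\star y+\Xi)=(\partial_t+\bar u_M\cdot\nabla+M^2)Q_M+\sigma_M
\end{equation}
as distributions, up to a function of time only, and
$$\|Q_M\|_{L^\infty_{t,x}}\lesssim M^{\gamma-1-\kappa},\qquad\|\sigma_M\|_{L^1_{t,x}}\lesssim M^{-2-\kappa}\mathbf D .$$
\end{lemma}

\begin{proof}
\emph{Step 1: moving frames.} For $a\in\T^d$ let $X=X^a$ solve $\dot X=\bar u_M(t,X)$, $X_0=a$. The map $a\mapsto X_t^a$ preserves volume. Since $X$ is adapted, L\'evy's characterisation shows that $\tilde W=\int_0^\cdot dW_s(\cdot+X_s)$ has the law of $W$. Since $X$ is $C^1$, each Fourier mode of $\tilde W$ is defined pathwise by integration by parts, for all $a$ at once.

Call $a$ \emph{good} if $N_*(\tilde W)\le M$. The set of bad $a$ has expected measure $\PP(N_*>M)$. By Markov's inequality, outside an event of probability $\lesssim_bK^{-b}$, we have $N_*(W)\le M_0$ and the bad set has measure at most $M^{-10}$ for every $M\ge M_0$. We work outside this event.

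Put $\tilde w=w(\cdot+X)-\dot X$, $\tilde y=y(\cdot+X)$ and $\tilde u=\tilde w+\tilde y$. By Galilean invariance,
$$\tilde u=h+\tilde z+G(\tilde u\star\tilde u),\qquad h=e^{t\Delta}u_0(\cdot+a)-\dot X,$$
where $\tilde z$ and $\tilde\Xi$ are built from $\tilde W$. For good $a$, let $Z$ be given by Proposition \ref{small} for $\tilde W$ at scale $M$. If $M>\ell$, we instead take $Z=0$ and $c_M=0$ throughout this proof.

\emph{Step 2: comparison with $Z$.} In this step $a$ is good and spatial norms refer to $\nu_M$. Let
\begin{gather*}
m(t)=\|w(\cdot+X)-S_MRw(X)\|_2+M^{-1}\|\nabla\tilde w\|_2+M^{-1}\|\nabla e^{t\Delta}\tilde w(0)\|_2,\\
\lambda(t)=M^\gamma+\lambda_1(t),\qquad\lambda_1(t)=\sum_{N>M}N^\gamma e^{-N^2t/16}.
\end{gather*}
Volume preservation and $\int|x|^2d\nu_M\lesssim M^{-2}$ give the first of the bounds
\begin{equation}\label{mint}
\int_{\T^d}\int_0^Tm^2\,dt\,da\lesssim M^{-2}\mathbf D,\qquad\int_0^T\lambda_1^2\,dt\lesssim M^{2\gamma-2};
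\end{equation}
the second is immediate. For $N>M$ we have
\begin{equation}\label{mw}
\|\tilde w\|_2\lesssim m+M^\gamma,\qquad\|\Delta_N\tilde w\|_2+\|\Delta_Ne^{t\Delta}\tilde w(0)\|_2\lesssim\frac MN\,m .
\end{equation}
We claim that
\begin{equation}\label{claim}
\|S_M(\tilde y\star\tilde y-Z\star Z)\|_1\preceq M^{3\kappa}\lambda^2+M^{-\kappa}m^2 .
\end{equation}
If $M>\ell$, then $S_M(\tilde y\star\tilde y)=S_M(R\tilde y\otimes S_{4M}\tilde y)=O(M^{2\gamma})$, and the claim holds.

For $M\le\ell$, apply Lemma \ref{lin} with $p=2$ and $v=\tilde u-Z$. By \eqref{mw}, $H\lesssim M^\gamma m+\lambda^2$. Let $r=v-\tilde w=\tilde y-Z$. The second expression shows that $r$ has mean zero and $|\Delta_Nr|\le CN^\gamma$. The first then shows that
$$|\Delta_Nr|\lesssim|\Delta_N(v-h)|\wedge N^\gamma+\big(N^\gamma|\Delta_N(e^{t\Delta}\tilde w(0)-\tilde w)|\big)^{1/2}+N^\gamma e^{-N^2t/8}.$$
We sum this over $N\ge4M$, using \eqref{trunc} and \eqref{mw}, and bound the lower blocks by $CM^\gamma$. This gives
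$$\|r\|_2^2\preceq\lambda^2+M^\gamma m+M^{-4\kappa}\big(\|v\|_2^2+H\big).$$
Here $\|v\|_2^2\lesssim m^2+M^{2\gamma}+\|r\|_2^2$. Since $M$ is large, the term $\|r\|_2^2$ on the right can be absorbed. With $\Theta=M^{2\kappa}\lambda^2+M^{-2\kappa}m^2$, we obtain
$$\|r\|_2^2+H\preceq\Theta,\qquad\|v\|_2^2+\|\tilde w\|_2^2\preceq M^{2\kappa}\Theta,\qquad M^{2\gamma}\le M^{-2\kappa}\Theta .$$
Expanding $\tilde u\star\tilde u$ in two ways gives
$$\tilde y\star\tilde y-Z\star Z=Vv+(v\star v-\tilde w\star\tilde w)-(\tilde w\star\tilde y+\tilde y\star\tilde w).$$
By \eqref{Vv} with $N=2M$,
$$\|S_MVv\|_1\preceq M^\beta\|v\|_2+M^{\beta-1}\|v\|_2^2+H\preceq\Theta.$$
The second term has norm $\lesssim\|r\|_2(\|v\|_2+\|\tilde w\|_2)$, which is $\preceq M^\kappa\Theta$ by Young's inequality. We split the third term as in the proof of \eqref{comm}. After applying $S_M$, its norm is
$$\lesssim M^\gamma\|\tilde w\|_2+\sum_{N\ge16M}N^\gamma\frac MN\,m\lesssim\Theta .$$
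This proves \eqref{claim}.

\emph{Step 3: good trajectories.} Let $e(t)=S_M(\tilde y\star\tilde y-Z\star Z)(t,0)$. Since $S_M=S_{2M}S_M$, the function $|e|$ also obeys \eqref{claim}. Note that $3\kappa+2\gamma=1+\gamma-\kappa$. By \eqref{mint}, for a suitable $C$,
$$\int_0^T\big(|e|-CM^{1+\gamma-\kappa}\big)_+dt\lesssim M^{\gamma-1-\kappa}+M^{-\kappa}\int_0^Tm^2dt .$$
If $\int_0^Tm^2\le M^{\gamma-1}$, put $e_1=e$. Otherwise let $e_1$ be $e$ truncated at the level $CM^{1+\gamma-\kappa}$. In both cases
$$\|J_Me_1\|_\infty\lesssim M^{1+\gamma-\kappa},\qquad\int_0^T|e-e_1|\,dt\lesssim M^{-\kappa}\int_0^Tm^2dt .$$
Define
$$Q_M(t,X_t)=M^{-2}J_M\big[S_M(Z\star Z-c_M+\tilde\Xi)(\cdot,0)+e_1\big](t),\qquad\sigma_M(t,X_t)=(e-e_1)(t).$$
Along the trajectory, \eqref{stress} then holds up to $c_M(t)$, which does not depend on $a$. The required bounds follow from Proposition \ref{small}(i), the inequality $\beta<\gamma-\kappa$, and \eqref{mint}.

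\emph{Step 4: bad trajectories.} Let $Z^0$ be the field $Z$ built from $W$ itself, and put
$$Q^0=M^{-2}J_MS_M(Z^0\star Z^0-c_M+\Xi),\qquad e^0=S_M(y\star y-Z^0\star Z^0).$$
The proof of \eqref{claim} applies with $X\equiv0$, Lebesgue measure, and $m=\|\nabla w\|_2+\|\nabla e^{t\Delta}w(0)\|_2$, because \eqref{mw} still holds. With Bernstein's inequality it gives $\|e^0\|_{L^1_tL^\infty_x}\lesssim M^5\mathbf D$. Also $|Q^0|+M^{-1}|\nabla Q^0|\lesssim M^{\beta-1}$ and $\|\bar u_M\|_\infty\lesssim M^{3/2}(1+\cD^{1/2})$.

On bad trajectories take $Q_M=Q^0$ and $\sigma_M=e^0-\bar u_M\cdot\nabla Q^0$. Then \eqref{stress} holds along them with the same $c_M$. They contribute $O(M^{-5}\mathbf D)$ to $\|\sigma_M\|_{L^1}$.

Finally, multiply the identity along each trajectory by a test function evaluated at $(t,X_t^a)$, and integrate in $t$ and $a$. Since the flow preserves volume, this gives \eqref{stress} as distributions.
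\end{proof}

\subsection{The a priori bound}

By \eqref{wy}, $\cD\ge c_1\cE$ for a constant $c_1>0$ independent of $T$. From now on $T=\max(1,12/c_1)$.

\begin{proposition}\label{energy}
Let $K\ge1$, and let $u=u^{n,\ell}$ start from a smooth $u_0$ with $\cE(u_0)\le K^2$. With probability at least $1-C_bK^{-b}$, uniformly in $n,\ell,u_0$, we have $N_*\le M_0$ and
\begin{equation}\label{apriori}
\sup_{t\le T}\cE(u(t))\le2K^2,\qquad\int_0^T\cD(u)\,dt\le3K^2,\qquad\cE(u(T))\le\tfrac12K^2 .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $K$ is large and that the conclusion of Lemma \ref{key} holds. We correct $u_L$ by $Q_M$ in the region where $L|u_L|\simeq M^2$.

\emph{Step 1: the corrected blocks.} For $M\ge\bar L:=\max(2L,M_0)$ let $u_{L,M}=u_L+\cT_LQ_M$. Since $\cT_L=\cT_LS_M$, equations \eqref{app} and \eqref{stress} give
\begin{equation}\label{block}
(\partial_t+\bar u_L\cdot\nabla)u_{L,M}=\Delta u_L-B_L+e_{L,M},
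\end{equation}
where
$$e_{L,M}=S_LRy\cdot\nabla\Lambda_Ly-M^2\cT_LQ_M-\cT_L\sigma_M+\big[\bar u_L\cdot\nabla\cT_LQ_M-\cT_L(\bar u_M\cdot\nabla Q_M)\big].$$
The noise has cancelled, so the trigonometric polynomial $u_{L,M}$ is absolutely continuous in time.

The first two terms of $e_{L,M}$ are $O(A)$, where $A=LM^{1+\gamma-\kappa}$. The bracket is bounded by
$$\|Q_M\|_\infty\int|\nabla k_L(x')|\,|\bar u_L(x)-\bar u_M(x-x')|\,dx'.$$
Here $y$ contributes $O(A)$, and $w$ contributes a function $g$ with $\|g\|_2\lesssim LM^{\gamma-1-\kappa}\cD^{1/2}$. Using $g\le A+g^2/A$, we conclude that
\begin{equation}\label{err}
|e_{L,M}|\le CLM^{1+\gamma-\kappa}+e'_{L,M},\qquad\|e'_{L,M}\|_{L^1_{t,x}}\lesssim LM^{-2-\kappa}\mathbf D .
\end{equation}

\emph{Step 2: the corrected energy.} Write $\varphi_L=\sum_{M\ge\bar L}\varphi_{L,M}$, where
$$\varphi_{L,\bar L}(s)=\varphi_L(s)\chi(Ls/\bar L^2),\qquad\varphi_{L,M}(s)=\varphi_L(s)\big[\chi(Ls/M^2)-\chi(4Ls/M^2)\big]\quad(M>\bar L).$$
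Then $|\varphi_{L,M}^{(j)}(s)|\lesssim t_L^{2-j}\psi_j(|s|/t_L)$ for $j\le2$, and $|\varphi_{L,M}'|\lesssim M^2/L$. Put
$$\tilde\cE_L=\sum_M\int\varphi_{L,M}(u_{L,M}),\qquad\tilde a_L=\sum_M\varphi_{L,M}'(u_{L,M}).$$
Since $\bar u_L$ is divergence free, \eqref{block} gives
\begin{equation}\label{dE}
\frac d{dt}\tilde\cE_L=\langle\tilde a_L,\Delta u_L-B_L\rangle+\sum_M\langle\varphi_{L,M}'(u_{L,M}),e_{L,M}\rangle .
\end{equation}

Let $\delta_L=\bar L^{-\kappa}$ and $\cR_L=\delta_L^{1/2}\cE_L+t_L^2\delta_L^{p_0/2}$. Then
$$\sum_M|\cT_LQ_M|\lesssim t_L\delta_L,\qquad\sum_L\cR_L\lesssim M_0^{-\kappa/2}(1+\cE),\qquad\sum_LL^2\cR_L\lesssim M_0^{-\kappa/2}(1+\cD).$$
For $s\ge0$ and $\delta\le1$, treating the cases $s\ge\delta^{1/2}$ and $s<\delta^{1/2}$ separately gives
\begin{equation}\label{young}
\delta^2\psi_2(s+\delta)^2\le\delta\psi_1(s+\delta)\lesssim\delta^{1/2}\psi_0(s)+\delta^{p_0/2}.
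\end{equation}
The mean value theorem gives $|\tilde a_L-a_L|\lesssim t_L\delta_L\psi_2(|u_L|/t_L+\delta_L)$, and a similar bound for the energy densities. With \eqref{young} we obtain
$$|\tilde\cE_L-\cE_L|+\|\tilde a_L-a_L\|_2^2\lesssim\cR_L,\qquad\|\tilde a_L-a_L\|_\infty\lesssim t_L\delta_L,\qquad\int|\tilde a_L-a_L||\Delta u_L|\lesssim L^2\cR_L .$$
For the last bound, apply \eqref{young} with $s=(|u_L|+L^{-2}|\Delta u_L|)/t_L$, and then \eqref{jensen}. Combining these bounds with \eqref{comm} and \eqref{coerc}, we get
\begin{equation}\label{mainterm}
\sum_L\langle\tilde a_L,\Delta u_L-B_L\rangle\le-\tfrac12\cD+CM_0^{-\kappa/4}(1+\cD).
\end{equation}

\emph{Step 3: the errors.} After integration in time, the terms $e'_{L,M}$ contribute at most $C\sum_{M\ge M_0}\sum_{L\le M}M^{-\kappa}\mathbf D\lesssim M_0^{-\kappa/2}\mathbf D$. By \eqref{err}, it remains to bound
$$I_{L,M}=LM^{1+\gamma-\kappa}\int|\varphi_{L,M}'(u_{L,M})|.$$
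\begin{itemize}
\item Suppose $M>\bar L$. Where the integrand is nonzero, $|u_{L,M}|\simeq M^2/L$ and $|u_{L,M}|\ge M$, while $|\cT_LQ_M|\le M/2$. So $|u_L|\simeq M^2/L$ and $|u_L|\ge t_L$ there, and the integrand is $\lesssim LM^{-2}\varphi_L(u_L)$. Hence $I_{L,M}\lesssim M^{-5\kappa}L^2\cE_L$.
\item If $M=\bar L=2L$, then $I_{L,M}\lesssim L^2t_L^2\int\delta_L\psi_1(|u_L|/t_L+\delta_L)\lesssim L^2\cR_L$.
\item If $M=M_0>2L$, then $I_{L,M}\lesssim LM_0^{2-5\kappa}(\cE_L^{1/2}+t_L)\lesssim M_0^{-5\kappa}(\cD+K^2)$. There are $O(\log M_0)$ such terms.
\end{itemize}
Integrate \eqref{dE} and sum over $L$. With \eqref{mainterm} we obtain, for $0\le s\le t\le T$,
$$\cE(u(t))+\frac12\int_s^t\cD\le\cE(u(s))+CM_0^{-\kappa/4}\Big(\mathbf D+\sup_{[0,T]}\cE\Big).$$
All terms are finite because $u$ is smooth in space. For large $K$, the case $s=0$ gives the first two bounds in \eqref{apriori}. There is then $s\le T$ with $\cE(u(s))\le3K^2/(c_1T)\le K^2/4$. Using this $s$ and $t=T$ gives the third bound.
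\end{proof}

\section{Two dimensional case}

\begin{theorem}\label{two}
Let $d=2$, let $\phi$ satisfy \eqref{noise} with any $\theta\in[0,1)$, and let $\eta\in(\theta,1)$.
\begin{itemize}
\item[(i)] For every $u_0\in\mathcal C^{-\eta}$, the solution of \eqref{ns} is almost surely global.
\item[(ii)] There is $c>0$ such that for all $j\ge1$ and $t\ge0$,
\begin{equation}\label{lyap}
\E\,\cE(u(t))^j\le C_j\big(e^{-ct}\cE(u_0)^j+1\big).
\end{equation}
In particular $\sup_{t\ge0}\E\|u(t)\|_{H^{-1}}^j<\infty$.
\item[(iii)] There is an invariant probability measure $\mu$ on $\mathcal C^{-\eta}$.
\item[(iv)] If the noise is non-degenerate, then $\mu$ is unique and, for some $c,C>0$,
\begin{equation}\label{mix}
\|P_t(u_0,\cdot)-\mu\|_\TV\le C\big(1+\cE(u_0)\big)e^{-ct},\qquad t\ge0 .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
For use in Section 6, we also treat the case $d=3$, $\ell<\infty$.

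(i) Let $K^2>\cE(u_0)$. Let $u^n$ solve \eqref{app} from $S_nu_0$, so that $\cE(S_nu_0)\le K^2$ for large $n$. We show that on the event of Proposition \ref{energy}, with $M=M_0$, the function $v=u^n-Z$ is bounded in $E_T$ independently of $n$. Constants $C'$ may depend on $K,\ell,u_0$.

If $\ell<\infty$, then $\|Rv\|_{L^\infty_{t,x}}\le C'$ by \eqref{embed}. So \eqref{fix} is a linear equation with bounded coefficient, and \eqref{ops} on successive short intervals gives the bound.

If $d=2$, define $p\in(2,\infty)$ by $\frac1p+\frac1q=\frac12$. By \eqref{wy}, \eqref{apriori} and the Gagliardo-Nirenberg inequality, $\|w\|_{L^qL^p}\lesssim K$. The function $r=v-w=y-Z$ satisfies $|\Delta_Nr|\lesssim N^\gamma$, and hence
$$|\Delta_Nr|\lesssim|\Delta_N(v-h)|\wedge N^\gamma+|\Delta_Nh|+N^{\gamma\varepsilon}|\Delta_Nw|^{1-\varepsilon}.$$
Choose $\varepsilon>0$ with $(1-\varepsilon)\min(p,q)\ge2$. For $p',q'\ge2$, Bernstein's inequality and interpolation give $\|\Delta_Nw\|_{L^{q'}L^{p'}}\lesssim KN^{1-2/p'-2/q'}$. So the last term has $L^qL^p$ norm $\lesssim KN^{(\gamma-1)\varepsilon}$. Also $\sum_N\|\Delta_Nh\|_{E_T}\lesssim\|u_0\|_{-\eta}$. Summing \eqref{trunc} over $N\ge4M_0$ yields
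$$\|v\|_{L^qL^p}\le C'+CM_0^{-2\kappa}\|v\|_{L^qL^p}.$$
Thus $\|v\|_{L^qL^p}\le C'$ for large $K$.

Next, $\|e^{t\Delta}\Pi\dv\|_{L^p\to L^\infty}\lesssim t^{-1+1/q}$. By the Hardy-Littlewood-Sobolev inequality, $G$ and all $G_N$ map $L^{q/2}L^p$ to $L^qL^\infty$ with uniformly bounded norms. So does $\cB$, because $S_{2\hat N}V_{\hat N}G_{>\hat N}$ has norm $\lesssim\hat N^{\beta-1}$ on $L^{q/2}L^p$. On any time interval we therefore have
$$\|\cB(v\star v)\|_{L^qL^\infty}\lesssim\|v\|_{L^qL^p}\|v\|_{L^qL^\infty}.$$
Split $[0,T]$ into at most $C'$ short intervals $I_i=[s_i,s_{i+1}]$ on which $\|v\|_{L^qL^p}$ is small. By \eqref{fix}, \eqref{ops} and causality, $\|v\|_{L^q(I_i;L^\infty)}\le C'(1+\|v\|_{E_{s_i}})$. This proves the bound in $E_T$.

With probability at least $1-C_bK^{-b}$, the event of Proposition \ref{energy} occurs for infinitely many $n$. In that case the limit $v$ is bounded in $E_t$ for $t<\zeta\wedge T$, so $\zeta\ge T$. Letting $K\to\infty$ and using the Markov property gives $\zeta=\infty$ almost surely. Since $\cE$ and $\cD$ are continuous, $u$ itself satisfies \eqref{apriori} with probability at least $1-C_bK^{-b}$, whenever $K\ge1$ and $K^2>\cE(u_0)$. The constant $C_b$ does not depend on $\ell$.

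(ii) Integrating these tail bounds in $K$ gives
$$\E\,\cE(u(T))^j\le2^{-j}\cE(u_0)^j+C_j,\qquad\E\sup_{t\le T}\cE(u(t))^j\le2^j\cE(u_0)^j+C_j .$$
Iteration gives \eqref{lyap}, uniformly in $\ell$. The last assertion follows from \eqref{embed}.

(iii) Fix $u_0$. We claim that for some $\eta'<\eta$,
\begin{equation}\label{tight}
\lim_{A\to\infty}\ \sup_\ell\ \sup_{t\ge0}\int_t^{t+1}\PP\big(\|u(s)\|_{-\eta'}>A\big)\,ds=0 .
\end{equation}
For $\eta'=\gamma$, \eqref{tight} follows from \eqref{embed}, \eqref{apriori}, \eqref{lyap} and the Markov property. Suppose that it holds for some $\eta'\in[\eta,\gamma]$, and let $\eta''=\max(\beta,(3\eta'-1)/2)$. Apply \eqref{smooth} with $\eta'$ in place of $\eta$, starting at time $s-t_0$. This gives
$$\int_t^{t+1}\PP\big(\|u(s)\|_{-\eta''}>C(A,M)\big)ds\le t_0+\PP(N_*>M)+\int_t^{t+1}\PP\big(1+\|u(s)\|_{-\eta'}>A\big)ds .$$
So \eqref{tight} holds for $\eta''$. After finitely many such steps the exponent is below $\eta$, which proves the claim.

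Balls of $\|\cdot\|_{-\eta'}$ are then relatively compact in $U$. The semigroup is Feller by Theorem \ref{local} and (i). The Krylov-Bogoliubov theorem gives $\mu$.

(iv) Let $\cE(u_0),\cE(u_0')<K^2$ with $K$ large. By \eqref{apriori}, \eqref{embed} and Fubini's theorem, there are $A=A(K)$ and a deterministic time $s\le T$ at which each of the two solutions satisfies $\|u(s)\|_{-\gamma}\le A$ with probability at least $\frac12$. We apply \eqref{overlap} with $\gamma$ in place of $\eta$. This is legitimate because the solutions in the two spaces are limits of the same approximations, and both Borel $\sigma$-fields are generated by the Fourier coefficients. We obtain
\begin{equation}\label{smallset}
\|P_t(u_0,\cdot)-P_t(u_0',\cdot)\|_\TV\le1-\tfrac14c(A),\qquad t\ge T+1,
\end{equation}
uniformly in $\ell$. By \eqref{lyap} and \eqref{smallset}, Harris' theorem in the Appendix applies with Lyapunov function $\cE$.
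\end{proof}

\section{Three dimensional case}

The estimates of Section 5 are uniform in the Leray cutoff. We remove this cutoff by compactness, as Da Prato and Debussche \cite{DD03} did for Galerkin approximations with trace-class noise.

\begin{theorem}\label{three}
Let $d=3$, $\theta\in[0,\frac12)$ and $\eta\in(\theta+\frac12,1)$, and let the noise be non-degenerate. Every sequence of finite cutoffs $\ell\to\infty$ has a subsequence along which $P_t^\ell(u_0,\cdot)$ converges weakly, for all $t\ge0$ and $u_0\in U$, to a probability measure $\bar P_t(u_0,\cdot)$ on $U$. Every such limit has the following properties.
\begin{itemize}
\item[(i)] $(\bar P_t)$ is a Markov semigroup satisfying \eqref{tv}. In particular it is strong Feller.
\item[(ii)] It extends the local solution $u$ of \eqref{ns}: for every Borel set $B\subset U$,
$$\bar P_t(u_0,B)\ge\PP\big(u(t)\in B,\ t<\zeta\big).$$
\item[(iii)] It satisfies \eqref{lyap} and has a unique invariant probability measure $\mu$, for which \eqref{mix} holds.
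\end{itemize}
\end{theorem}

\begin{proof}
By Section 5, $P_t^\ell$ is conservative for $\ell<\infty$. By Theorem \ref{local} and a diagonal argument, $u^\ell\to u$ almost surely, locally uniformly on $[0,\zeta)$. In particular $u^\ell(s)\to u_0$ in probability as $s\to0$, uniformly in $\ell$. The Markov property gives
$$\|P_{t+s}^\ell(u_0,\cdot)-P_t^\ell(u_0,\cdot)\|_\TV\le\E\|P_t^\ell(u^\ell(s),\cdot)-P_t^\ell(u_0,\cdot)\|_\TV .$$
With \eqref{tv}, this shows that the maps $(t,u_0)\mapsto P_t^\ell(u_0,\cdot)$ are equicontinuous in total variation on $(0,\infty)\times U$. The time averaged bound \eqref{tight} therefore implies tightness of $\{P_t^\ell(u_0,\cdot)\}_\ell$ at each fixed $t>0$. Choose a subsequence converging weakly on a countable dense set of pairs $(t,u_0)$. By equicontinuity it converges for all pairs.

For bounded continuous $\Psi$, equicontinuity gives $P_t^\ell\Psi\to\bar P_t\Psi$ uniformly on compact sets. Together with tightness, this lets us pass to the limit in $P_{s+t}^\ell\Psi=P_s^\ell P_t^\ell\Psi$. Total variation distance is lower semicontinuous under weak convergence, and so is the integral of $\cE^j$. Hence \eqref{tv}, \eqref{lyap} and \eqref{smallset} hold for $\bar P_t$. This proves (i), and Harris' theorem gives (iii).

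Finally, for bounded continuous $\Psi\ge0$, Fatou's lemma gives $\bar P_t\Psi(u_0)\ge\E[\Psi(u(t))\mathbf 1_{t<\zeta}]$. This implies (ii).
\end{proof}

\section*{Appendix}

We use Harris' theorem in the form stated in the introduction of \cite{HMS11}.

\medskip
\noindent{\bf Theorem A.} Let $(P_t)$ be a Markov semigroup on a Polish space, and let $F\ge0$ be measurable. Suppose that $P_tF\le Ce^{-ct}F+C$ for all $t\ge0$, with $c,C>0$. Suppose also that there is $t_*>\max(0,c^{-1}\log C)$ such that, for every $K>0$,
$$\sup_{F(x),F(x')\le K}\|P_{t_*}(x,\cdot)-P_{t_*}(x',\cdot)\|_\TV<1 .$$
Then $(P_t)$ has a unique invariant probability measure $\mu$. Moreover, there are $c',C'>0$ such that $\|P_t(x,\cdot)-\mu\|_\TV\le C'(1+F(x))e^{-c't}$ for all $x$ and all $t\ge0$.

\end{document}
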